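\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb,enumitem,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{claim}{Claim}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}

\title{Rainbow cycles missing at most one vertex in properly edge-colored complete graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that, for large $n$, every properly edge-colored complete graph on $n$ vertices has a rainbow cycle on at least $n-1$ vertices, apart from a single exceptional coloring for each $n$ of the form $2^k-2$. In particular, every $1$-factorization of a large complete graph has a cycle that uses each color exactly once. This improves the bound $n-O(\sqrt n\log n)$ of Balogh and Molla and the recent bound $n-O(1)$ of Bowtell, Montgomery, M\"uyesser and Pokrovskiy. We also show that $2n-2$ colors force a rainbow Hamiltonian cycle, which is sharp for infinitely many $n$.
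\end{abstract}
\maketitle

\section{Introduction}

An edge-coloring is \textit{proper} if edges that share a vertex receive different colors, and a subgraph is \textit{rainbow} if no color is repeated on it. A proper edge-coloring of $K_n$ with only $n-1$ colors is a \textit{$1$-factorization}.

Much of the work on long rainbow paths and cycles goes back to a conjecture of Andersen~\cite{A}.
\begin{conjecture}
In any proper edge-coloring of $K_n$, some rainbow path covers $n-1$ vertices.
\end{conjecture}
The \textit{binary coloring} on a set $V\subseteq\F_2^k$ gives the edge $xy$ the color $x+y$. Maamoun \& Meyniel \cite{mm} showed that it has no rainbow Hamiltonian path when $V=\F_2^k$ and $k\ge2$.

For cycles, Akbari, Etesami, Mahini \& Mahmoody \cite{aemm} obtained length $n/2-1$, and Gy\'arf\'as, Ruszink\'o, S\'ark\"ozy \& Schelp \cite{grss} obtained $(4/7-o(1))n$. Alon, Pokrovskiy \& Sudakov \cite{aps} reached $n-O(n^{3/4})$. Balogh \& Molla \cite{bm} improved this to $n-O(\sqrt n\log n)$, and also found a Hamiltonian cycle with $n-O(\log^2n)$ colors. The strongest earlier result is due to Bowtell, Montgomery, M\"uyesser \& Pokrovskiy \cite{bmmp}.
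\begin{theorem}\label{bmmp}
There is a constant $C$ such that, for large $n$, every properly edge-colored $K_n$ has a rainbow path on $n-1$ vertices and a rainbow cycle on at least $n-C$ vertices.
\end{theorem}
We prove that cycles achieve the bound that Andersen conjectured for paths, with one exception.
\begin{theorem}\label{main}
Let $n$ be sufficiently large. A properly edge-colored $K_n$ has a rainbow cycle on at least $n-1$ vertices if and only if it is not isomorphic to the binary coloring on $\F_2^k$ with two points removed.
\end{theorem}
The exception is easy to see. It has $n+1$ colors, which sum to zero, and the colors on any cycle also sum to zero. So a rainbow cycle cannot miss exactly one or exactly two colors. Deleting a vertex and applying Theorem~\ref{main} shows that its longest rainbow cycle has exactly $n-2$ vertices.

For a $1$-factorization, Theorem~\ref{main} gives a rainbow cycle that uses every color, so $n-1$ cannot be increased. Gould, Kelly, K\"uhn \& Osthus \cite{gkko} had found such a cycle in almost all $1$-factorizations. We do not decide in general when a rainbow Hamiltonian cycle exists, but our proof gives the following.
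\begin{theorem}\label{many}
Let $\varepsilon>0$ and let $n$ be sufficiently large. If a properly edge-colored $K_n$ has at least $(1+\varepsilon)n$ colors and no rainbow Hamiltonian cycle, then deleting some vertex leaves a $1$-factorization. In particular, it has exactly $2n-3$ colors.
\end{theorem}
Thus $2n-2$ colors suffice. This is sharp for $n=2^k+1$: join a new vertex to the binary coloring on $\F_2^k$ using new colors.

Both proofs rest on the next theorem, whose terms are defined below. It says that, after a few deletions, any two intersecting edges can be exchanged by a bounded local move.
\begin{theorem}\label{robust}
Every dense set can be made robust by deleting a small set.
\end{theorem}
From it we deduce that the only obstruction to completing a path forest to a cycle is one bounded integer vector (Theorem~\ref{complete}). We then remove this obstruction, first modulo $2$, and then entirely by choosing which vertex to omit.

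Several ideas are borrowed. Switchers, the absorption of edges of one color, and the addition of leftover elements come from Montgomery's work on transversals in Latin squares \cite{rbs}. M\"uyesser \& Pokrovskiy \cite{mp} developed zero-sum absorption for group tables. Lemma~\ref{router} is a version of the Hamilton routers of \cite{bmmp}, where Janzer's theorem (Theorem~\ref{janzer}) is also used to build gadgets.

\subsection{Definitions and notation}

Throughout, $G$ is a properly edge-colored complete graph on a set $V$ of $n$ vertices, $n$ is large, logarithms are natural, and
\[
\delta=e^{-\sqrt{\log n}},\qquad K=\lceil1/\delta\rceil,\qquad L=\lceil\log^4n\rceil,\qquad t=n^{0.999}.
\]
Note that $K=n^{o(1)}$ exceeds every fixed power of $\log n$. A set is \textit{small} if it has size $O(\delta n)$. Implicit constants in a conclusion may depend on those in the hypothesis.

The \textit{elements} of $G$ are its vertices and its colors. We regard an edge as the set of its two ends and its color. Two elements $x,y$ lie in at most one edge, and we write $x\circ y$ for its third element. A \textit{matching} is a family of edges that are pairwise disjoint as $3$-sets. Path forests are regarded as sets of edges, and their elements are the elements of these edges.

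For a set $X$ of elements, $G[X]$ consists of the edges contained in $X$. We call $X$ \textit{dense} if it has $n+O(\delta n)$ vertices and $n+O(\delta n)$ colors, each of its vertices is in $n-O(\delta n)$ edges of $G[X]$, and each of its colors is in $n/2-O(\delta n)$ edges of $G[X]$. Deleting a small set preserves this property.

A \textit{fork} is a pair of distinct intersecting edges. A \textit{trade} is a pair of matchings $(M,M')$ with the same union. We call $X$ \textit{robust} if, for every fork $e,f$ in $G[X]$ and every set $Q$ of at most $t$ elements outside $e\cup f$, there is a trade in $G[X\setminus Q]$ with $e\in M$, $f\in M'$ and $|M|\le10^5$.

Fix a dense set $X$. We identify sets with their indicator vectors, and write $\|z\|$ for the $\ell_1$-norm. The \textit{weight} $\omega$ is the linear map that is $1$ on vertices and $-2$ on colors, so edges have weight $0$. A \textit{tiling} of $z\in\Z^X$ expresses $z$ as a sum of edges of $G[X]$. The \textit{area} $\alpha(z)$ is the least number of summands needed to write $z$ as a sum of such edges and their negatives, and is $\infty$ if this is impossible. We write $z\approx z'$ if $\alpha(z-z')=O(1)$.

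Let $r_1,r_2,\dots$ be independent uniformly random vertices of $X$. Each $r_i$ is a \textit{term} with \textit{support} $\{i\}$. Suppose that $s$ is a term, that $s'$ is a fixed element of $X$ or a term whose support is disjoint from that of $s$, and that they are not both colors. Then $s\circ s'$, evaluated in $G[X]$, is a term whose support is the union of the supports. All our terms have bounded length.

\begin{lemma}\label{terms}
A term is defined with probability $1-O(\delta)$, and takes any given value with probability at most $(1+o(1))/n$. Two terms with different supports take any given pair of values with probability $O(n^{-2})$.
\end{lemma}
\begin{proof}
A term is an injective partial function of each variable in its support. This gives the bound for one value. For two terms, expose last a variable that lies in only one support. Finally, in $s\circ s'$ the two sides are independent, and given $s'$ only a small set of values of $s$ leaves $s\circ s'$ undefined.
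\end{proof}
So, with probability $1-O(\delta)$, boundedly many terms are all defined, avoid a given small set, and differ whenever their supports differ.

\section{Proof of Theorem~\ref{robust}}

We use the following case of \cite[Theorem~3.1]{j}.
\begin{theorem}\label{janzer}
For all $k\ge2$ and $s$ there is a $C$ with the following property. Suppose that a simple graph with $N$ vertices and at least $CN^{1+1/k}$ edges carries a symmetric conflict relation on its edges, and that each edge conflicts with at most $s$ edges at any given vertex. Then some $2k$-cycle has no two edges in conflict.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{robust}]
Start with a dense set $X$. While the current set is not robust, delete the five elements of a fork that witnesses this. Suppose for a contradiction that this happens $k=\lceil\delta n\rceil$ times. Let $P_i$ be the $i$th deleted set and $Q_i$ the corresponding forbidden set. Each $Q_i$ meets at most $t$ of the $P_j$. So Tur\'an's theorem gives $I\subseteq[k]$ of size $h=\lfloor k/3t\rfloor$ with $Q_i\cap P_j=\emptyset$ for all $i,j\in I$. Obtain $X'$ from $X$ by deleting the small set $\bigcup_{j\le k}P_j\cup\bigcup_{i\in I}Q_i$.

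Choose $i\in I$ uniformly at random. Write its fork as $e=\{y,a_2,a_4\}$, $f=\{y,a_1,a_3\}$, where $a_1,a_2$ are vertices. Then $a_3,a_4$ are both vertices or both colors. Define the terms $g_0=r_5\circ r_6$, $b_0=r_5$ and
\[
q_j=r_j\circ a_j,\qquad g_j=g_{j-1}\circ r_j,\qquad b_j=b_{j-1}\circ q_j\qquad(1\le j\le4).
\]
Put $c=g_4$ and $c'=b_4\circ r_6$. These two terms are colors, and they are the only ones with support $[6]$. Let $M$ consist of $e$, the edge $\{r_5,r_6,g_0\}$, the edges $\{a_j,r_j,q_j\}$ for odd $j$, and the edges $\{g_{j-1},r_j,g_j\}$, $\{b_{j-1},q_j,b_j\}$ for even $j$. Let $M'$ consist of $f$, the edge $\{b_4,r_6,c'\}$, and the edges of the last three kinds for the opposite parities.

With probability $1-O(\delta)$ all these terms lie in $X'$ and are distinct, except that possibly $c=c'$. Call such an outcome a \textit{gadget}. Its \textit{body} consists of its $23$ elements other than $c,c'$. The matching $M$ covers exactly the body and $c$, and $M'$ covers exactly the body and $c'$. If $c=c'$, this trade contradicts the choice of $Q_i$. So $c\ne c'$ in every gadget.

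For an element $x$ and a color $\gamma$, Lemma~\ref{terms} shows that the probability of a gadget with $c=\gamma$ and with $x$ in its body is $O(1/hn)$. The same holds for $c'$. Take a maximal family of gadgets in which any two with the same $c$, or with the same $c'$, have disjoint bodies. Each member excludes a random gadget with probability $O(1/hn)$, so the family has size $\Omega(hn)$. By a random partition of the elements, we may keep $\Omega(hn)$ members so that their colors $c$, their colors $c'$ and their bodies lie in three disjoint sets.

View these gadgets as the edges $cc'$ of a bipartite multigraph. It has a cycle whose bodies are pairwise disjoint. Indeed, two parallel edges form one, and if there are none then Theorem~\ref{janzer} gives one of length $4000$, because $h=n^{0.001-o(1)}$. Exchange $M$ and $M'$ in every second gadget of the cycle and take unions. The result is a trade with at most $32000$ edges on each side. If $i$ is the least index used, then this trade avoids $Q_i$ and all earlier deletions, and has the two edges of the $i$th fork on opposite sides. This is a contradiction.
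\end{proof}

\section{Completing a rainbow path forest}

In this section $X$ is dense and robust, and $Q$ is any set of $o(t)$ elements. A \textit{switcher} for disjoint sets $S,S'$ is a set $Z$, disjoint from both, such that $Z\cup S$ and $Z\cup S'$ both have tilings.

\begin{lemma}\label{switcher}
If $S,S'\subseteq X$ are disjoint and $\alpha(S-S')=k=o(t)$, then they have a switcher of size $O(k)$ that avoids $Q$.
\end{lemma}
\begin{proof}
Write $S-S'=\sum E-\sum E'$ for multisets $E,E'$ of $k$ edges in total, and call the elements of these edges old. Suppose that an old element $y$ lies in $e\in E$ and in $f\in E'$. If $e=f$, cancel them. Otherwise take a trade $(M,M')$ through $e,f$ whose set $Z_0$ of further elements avoids $Q$ and everything seen so far. Replace $e$ by $M'\setminus\{f\}$ and $f$ by $M\setminus\{e\}$. Both $\sum E$ and $\sum E'$ change by $Z_0-y$. After at most $3k$ steps no old element occurs on both sides. Then $\sum E=S+Z$ and $\sum E'=S'+Z$ for a set $Z$ of new elements.
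\end{proof}

A \textit{link} is a path of length two in $G[X]$. Any two vertices of $X$ are joined by a link whose other three elements avoid a given small set.

\begin{lemma}\label{router}
Let $T\subseteq X$ be a set of vertices, where $|T|\ge4$ is even and $|T|=o(t)$. There is a set $R\subseteq X\setminus(Q\cup T)$ of size $O(|T|)$, called a router, with the following property. For every pairing of $T$, there is a rainbow path forest with endpoint set $T$ and element set $T\cup R$ which, together with the pairing, forms a single cycle.
\end{lemma}
\begin{proof}
A trade through two edges at a common vertex consists of two rainbow path forests with the same elements and endpoints, but different pairings $\pi,\pi'$ of the endpoints. While there are at least six endpoints, choose $x$ with $\pi x\ne\pi'x$, put $u=\pi'x$, and choose an endpoint $v\notin\{x,\pi x,u,\pi u,\pi'\pi x\}$. Add the same link from $u$ to $v$ to both forests. This closes no cycle, and the partners of $x$ are now $\pi x$ and $\pi'v\ne\pi x$. We end with a bounded \textit{switch}, whose two states pair four endpoints differently.

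Take $|T|/2-1$ disjoint switches, join each to the next by one link, and link the $|T|$ remaining endpoints to $T$. Given a pairing of $T$, choose the states to minimize the number of cycles. If the two paths of a switch lay on different cycles, then changing its state would merge these cycles. So each switch lies on one cycle, and by the links this is the same cycle for all switches.
\end{proof}

The next lemma is due to Montgomery \cite{trees}; see also \cite[Lemma~5.17]{mp}.
\begin{lemma}\label{template}
For large $m$ there is a bipartite graph of maximum degree at most $100$ with classes $I_0$ and $I_1\cup I_2$, where $|I_0|=3m$ and $|I_1|=|I_2|=2m$, such that $I_0$ can be perfectly matched to $I_1\cup I$ for every $m$-set $I\subseteq I_2$.
\end{lemma}

\begin{lemma}\label{absorber}
For each of the following two properties, some set $A\subseteq X\setminus Q$ of size at most $n^{0.998+o(1)}$ has that property for all non-negative $Y\in\Z^X$ that vanish on $A$.
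\begin{enumerate}[label=(\alph*),noitemsep]
\item If $\|Y\|\le n^{0.9}$ and $\omega(Y)=4$, then $A+Y-Z$ has a tiling for some set $Z$ of four vertices of $A$.
\item If $\alpha(Y)\le K^2$, then $A+Y$ has a tiling.
\end{enumerate}
Moreover, every edge of the tiling contains a vertex of $A$.
\end{lemma}
\begin{proof}
Fix an edge $e_0$ of $G[X\setminus Q]$, with an end $v_0$ and color $c_0$. For $x\in\{v_0,c_0\}$, an \textit{$x$-pair} is a set $e\setminus\{x\}$, where $e$ is an edge of $G[X]$ containing $x$. For vertices, write $x^*=x\circ c_0$ and $x\oplus y=(x\circ y)\circ v_0$.

We keep a multiset of \textit{pending} elements, which still have to be covered. Elements taken from a reservoir become pending. To \textit{merge} pending vertices $x,y$, take the $v_0$-pair $\{x\circ y,x\oplus y\}$ and use the edge $xy$; this leaves $x\oplus y$ pending. Four merges turn five pending vertices into
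\[
[p_1,p_2,p_3;a,a']=(((p_1\oplus p_2)\oplus a)\oplus p_3)\oplus a'.
\]
We use three procedures, whose inputs are pending elements other than $v_0$ and $c_0$.
\begin{enumerate}[label=(\arabic*)]
\item Given a color $c$, take the $c_0$-pairs containing $r_1$ and $r_1\circ c$, and use the edge of color $c$ at $r_1$. This replaces $c$ by two vertices.
\item Given eight vertices, take $\{r_i,r_i^*\}$ for $i\le6$. Identify these pairs with the edges of $K_4$, and give one member of each pair to each end of its edge. At each node of $K_4$ form $[p_1,p_2,p_3;a,a']$ from the three vertices given to it and two of the inputs. This replaces eight vertices by four.
\item Given vertices $a_1,\dots,a_4$, take $\{r_i,r_i^*\}$ for $i\le3$ and $\{r_4,r_4\circ v_0\}$. Perform the merges indicated below, and take the single color and the single vertex
\[
\gamma=[r_4,r_1,r_2;a_1,a_2]\circ r_3,\qquad w=[r_1^*,r_2^*,r_3^*;a_3,a_4]\circ(r_4\circ v_0).
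\]
The two edges that define $\gamma$ and $w$ then cover everything that is left.
\end{enumerate}
Each procedure takes at most $44$ elements, and they are terms. Those with equal supports are distinct whenever they are defined. In (1) this holds because $c\ne c_0$. In (2) and (3), the only case to check is when $x=p\oplus p'$ is merged with an input $a$. There $x\circ a\ne x\circ v_0=p\circ p'$, so the two $v_0$-pairs are disjoint. Hence, by Lemma~\ref{terms}, all elements taken are distinct with probability $1-O(\delta)$.

Let $s=\lceil n^{0.9}\rceil$ in (a) and $s=K^2$ in (b). The set $A$ will contain $e_0$ and a matching of $s$ further edges. Make $Y$ pending, together with enough of these $s$ edges that exactly $s$ colors are pending. Apply (1) to each color, which leaves $4s+\omega(Y)$ vertices. Apply (2) until four vertices remain. In (a) these form $Z$, and in (b) we finish with (3). The numbers $n_1$ of $c_0$-pairs and $n_2$ of $v_0$-pairs taken are $O(s)$ and do not depend on $Y$.

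In (b), summing the edges used gives $\alpha(\gamma+w-n_1c_0-n_2v_0)\le\alpha(Y)+O(s)\le K^3$. Form an auxiliary graph on $X$ by joining every color $\gamma$ and vertex $w$ for which this area is at most $K^3$. Repeatedly grow a ball in the remaining graph until its next layer is at most $1/100$ of its size, and remove both. The layers form a set $X_0$ with $|X_0|\le|X|/100$ whose deletion leaves components of diameter $O(\log n)$. In (3) we also require $\gamma,w\notin X_0$, which has probability at least $0.9$. In our application of (3), $\gamma$ and $w$ then lie in the same component.

By Lemma~\ref{terms}, for every input each procedure has $\Omega(n)$ pairwise disjoint valid outcomes outside $Q\cup e_0$. Independently give each element of $X\setminus(Q\cup e_0)$ one of the marks $1,2,3$, each with probability $p=n^{-0.002}$, or no mark. The reservoir consists of the $c_0$-pairs with both marks $1$, the $v_0$-pairs with both marks $2$ and, in (b), the single elements outside $X_0$ with mark $3$. By the Chernoff bound we may assume that it has $O(pn)$ elements and $\Theta(p^2n)$ pairs of each kind, and that for every input it contains $\Omega(p^{44}n)=\Omega(n^{0.912})$ disjoint outcomes. So all the procedures can be carried out disjointly. It remains to cover the part of the reservoir that is not taken. All sets added below are disjoint, avoid $Q$, and are put into $A$ along with the reservoir.

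Let $\mathcal P$ be the family of reservoir $c_0$-pairs, and apply Lemma~\ref{template} with $m=|\mathcal P|-n_1$. Identify $\mathcal P$ with a subset of $I_2$, discard the rest of $I_2$, and identify $I_1$ with further $c_0$-pairs. Represent each node of $I_0$ by a $4$-set, obtained by taking disjoint edges through the two members of some $c_0$-pair and deleting that pair. The union of such a $4$-set and a $c_0$-pair has area at most $4$. For each edge of the template, add a switcher for the corresponding union and the empty set. Whichever $n_1$ pairs are taken, a perfect matching of the template shows how to tile the rest of this structure. Treat the $v_0$-pairs in the same way.

For the single elements, note that switchers for $(S_1,S_0),\dots,(S_k,S_0)$ can cover all of the disjoint sets $S_0,\dots,S_k$ except any chosen one. Discard the single elements of a component unless they include both a color and a vertex. In each remaining component, choose such a color $\gamma_i$ and vertex $w_i$. Add switchers of the kind just described for the single colors of each component, for the single vertices of each component, and for the family of all pairs $\{\gamma_i,w_i\}$. Alternating sums along paths in the auxiliary graph show that the areas involved are $O(K^3\log n)$. If $\gamma,w$ lie in component $i$, cover all the pairs but the $i$th, all but $\gamma,w$ in component $i$, and all but $\gamma_j,w_j$ in each other component $j$.

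The total size is $O(pnK^3\log n)=o(t)$, so Lemma~\ref{switcher} provides all these switchers.
\end{proof}

\begin{lemma}\label{nibble}
If a dense set $X'$ has equally many vertices and colors, then $G[X']$ has a rainbow path forest that uses all but $O(n^{0.8})$ of these colors.
\end{lemma}
\begin{proof}
Let $b\in\mathbb R^{X'}$ have weight $0$, and let $\lambda$ be $2/n$ times its sum over the vertices. Assign the number $(b(x)+b(y)+2b(c)-\lambda)/n$ to each edge $xy$ of color $c$. The sum of these numbers at any element $x$ is $b(x)+O(\delta\|b\|_\infty)$, and the error again has weight $0$. Start with $2/n$ on every edge and correct the error repeatedly in this way. We obtain numbers $w_e=(2+O(\delta))/n$ that sum to exactly $2$ at each vertex and $1$ at each color.

Put $k=\lceil n^{0.2}\rceil$, and give each vertex a uniformly random level in $\Z_k$. Keep each edge $e$ between consecutive levels with probability $nw_e/3$, and orient it from level $i$ to level $i+1$. By the Chernoff bound we may assume that all in-degrees, out-degrees and color classes have size $(1\pm n^{-1/3})2n/3k$. The triples (tail, head, color) form a $3$-partite hypergraph with codegrees at most $1$. Molloy \& Reed \cite{mr} proved that such a hypergraph with maximum degree $\Delta$ has chromatic index $\Delta+O(\Delta^{2/3}\log^4\Delta)$. So one of its matchings misses $O(n^{3/4})$ colors. It corresponds to a rainbow union of disjoint paths and cycles, and each cycle has length at least $k$. Delete an edge from each cycle.
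\end{proof}

A \textit{frame} is a rainbow path forest $F$ in $G$ that has $O(\delta n)$ edges and has all its endpoints in $X$. Its \textit{demand} $D(F)\in\Z^X$ equals $2-d_F(v)$ at a vertex $v$, equals $0$ at the colors of $F$, and equals $1$ at the other colors. For $S\subseteq X$, let $\widehat S$ be $2$ at the vertices of $S$, $1$ at its colors, and $0$ elsewhere.

\begin{theorem}\label{complete}
There is a small set $W\subseteq X$ with the following property. Let $F$ be a frame that has at most $K$ elements in $W$ and satisfies $-6\le\omega(D(F))\le2$. Then there is a vector $z\in\Z^X$, called a remainder of $F$, such that $\|z\|\le9$, $\alpha(D(F)-z)<\infty$, and the following holds. If a frame $F'$ avoids a set $S\subseteq X$, and
\[
|F\triangle F'|+|S|\le K,\qquad \alpha\bigl(z+D(F')-D(F)-\widehat S\bigr)\le K,
\]
then some rainbow cycle contains all vertices of $F'$ and all vertices of $X\setminus S$.
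\end{theorem}
\begin{proof}
The sets $A$ in Lemma~\ref{absorber} have weight $0$, so they have an even number of vertices. An \textit{(a)-unit} is a set $A$ with property (a), together with a router for its vertices. A \textit{(b)-unit} is a set $A$ with property (b), two extra vertices, and a router for the vertices of $A$ and the extra ones. Take a tiling of $A$, pair the extra vertices with each other, and apply the router. This shows that the elements of a (b)-unit are exactly those of a rainbow path between its extra vertices. Let $W$ be a disjoint union of $K^2$ units of each kind.

Given $F$, ignore the units that it meets, and reserve one (a)-unit, with absorbing set $A$. Use links to join the paths of $F$ and the paths of the (b)-units into one path. Set aside $2-\omega(D(F))/2\le5$ unused colors. The demand not yet met outside the reserved unit now has weight $4$, so the unused vertices outnumber the unused colors by one. Apply Lemma~\ref{nibble} to the unused elements less one vertex. Afterwards the unmet demand $Y$ has weight $4$ and norm $O(n^{0.8})$.

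Add a tiling of $A+Y-Z$. This closes no cycle, since each new edge has an end in $A$, and that end has degree one. So we have paths that pair up the vertices of $A\setminus Z$. Pair $Z$ arbitrarily and apply the router. We obtain a rainbow path forest $F^*\supseteq F$ whose endpoint set is $Z$. Let $z$ consist of $Z$ and the colors set aside. Then $F^*\setminus F$ is a tiling of $D(F)-z$.

Now let $F'$ and $S$ be given. Delete from $F^*\setminus F$ the edges that contain an element of $S$ or of $F\triangle F'$, and then add $F'$. The result is rainbow and has maximum degree two. Each of its cycles contains an edge of $F'\setminus F$ and an edge outside $F'$; delete one edge of the latter kind from each cycle. We have deleted $O(K)$ edges of $G[X]$. The unmet part $Y\ge0$ of $D(F')-\widehat S$ is their sum plus $z+D(F')-D(F)-\widehat S$. So $\alpha(Y)=O(K)$.

Choose a (b)-unit that is disjoint from $F$, from all these changes and from the support of $Y$. Remove its path and add a tiling of $A'+Y$, where $A'$ is its absorbing set. As before, we have paths that pair up the vertices of $A'$ and the two extra vertices. The router closes them into the required cycle.
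\end{proof}

\section{The group of a dense set}

Let $X$ be dense, and fix a vertex $o\in X$. A \textit{difference} is a vector $x-y$, where $x,y$ are vertices of $X$, possibly equal.

\begin{lemma}\label{reduce}
\begin{enumerate}[label=(\alph*),noitemsep]
\item For every difference $d$ there is an injection $\tau_d$ from all but a small set of the vertices of $X$ to the vertices of $X$, such that $\alpha(\tau_du-u-d)\le4$.
\item If $\omega(z)=0$, then $\alpha(z-d)=O(\|z\|)$ for some difference $d$.
\item If $\omega(z)=-6$ and $\|z\|=O(1)$, then $z\approx c_1+c_2+c_3$ for three distinct colors of $X$ outside any given small set.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) If $d=x-y$, fix a vertex $r$ for which $c=x\circ r$ and $c'=y\circ r$ are defined in $G[X]$, and put $\tau_du=(u\circ c')\circ c$. The four edges involved give the bound.

(b) Using one edge for each color, write $z$ as a sum of $O(\|z\|)$ differences. Then combine these two at a time, using $d+d'\approx\tau_{d'}\tau_du-u$ for a suitable $u$.

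(c) Take $d\approx2c_0-2o-z$ for some color $c_0\in X$. Apply Lemma~\ref{terms} to $c_1=r_1\circ o$, $c_2=r_2\circ o$ and $c_3=\tau_d(r_1\circ c_0)\circ(r_2\circ c_0)$.
\end{proof}

Let $\Gamma$ be the quotient of $\Z^X$ by the subgroup generated by $o$ and the edges of $G[X]$, and let $\overline\Gamma=\Gamma/2\Gamma$. Write $\phi:\Z^X\to\Gamma$ and $\psi:\Z^X\to\overline\Gamma$ for the projections. A vector of weight $0$ has finite area exactly when $\phi$ vanishes on it. Every member of $\Gamma$ is $\phi(d)$ for a difference $d$, and hence equals $\phi(\tau_du-u)$ for $n-O(\delta n)$ vertices $u$. In particular, $|\Gamma|\le(1+o(1))n$.

Averaging shows that every integer function $f$ on a finite abelian group has a value $m$ with
\begin{equation}\label{avg}
\sum_a|f(a)-m|\le\max_b\sum_a|f(a)-f(a+b)|.
\end{equation}
Apply this to the number of vertices of $X$ with $\phi$-value $a$. Using the maps $\tau_d$ and $u\mapsto u\circ o$, we find $m\ge1$ such that
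\begin{equation}\label{equi}
\text{all but $O(\delta n)$ members of $\Gamma$ are the $\phi$-value of exactly $m$ vertices and $m$ colors.}
\end{equation}

Call $X$ \textit{wide} if it contains a set $U$ of $L$ vertices with $\alpha(2u-2u')\le L^5$ for all $u,u'\in U$, and \textit{narrow} otherwise.

\begin{lemma}\label{area}
Let $\omega(z)=0$ and $\|z\|=O(1)$.
\begin{enumerate}[label=(\alph*),noitemsep]
\item If $\psi(z)=0$, then $\alpha(z-2d)=O(\log^2n)$ for some difference $d$.
\item If $X$ is narrow and $\phi(z)=0$, then $\alpha(z)=O(L^3)$.
\item If $X$ is narrow, then $2\phi$ takes each value on fewer than $L$ vertices, and $|\overline\Gamma|\le2L$.
\end{enumerate}
\end{lemma}
\begin{proof}
Define $\alpha_2$ like $\alpha$, but allow doubled differences as summands too. A vector of weight $0$ has finite $\alpha_2$ exactly when $\psi$ vanishes on it.

\begin{claim}\label{split}
Let $\beta\in\{\alpha,\alpha_2\}$, let $d$ be a difference with $\beta(d)=N<\infty$, and let $k\ge1$. There are differences $d_1,\dots,d_k$ with $\beta(d_i)=O(N/k+k)$ and $\beta(d-\sum d_i)=O(k^2)$.
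\end{claim}
\begin{proof}
Write $d=b_1+\dots+b_k$ with $\beta(b_i)\le\lceil N/k\rceil$, and put $b_0=-d$. In each coordinate, match the positive units of the $b_i$ with the negative units. This gives vectors $b_{ij}=-b_{ji}$ with $\sum_jb_{ij}=b_i$ and $\sum_j\|b_{ij}\|=\|b_i\|$. By Lemma~\ref{reduce}(b), reduce $b_{ij}-\omega(b_{ij})o$ to a difference $d_{ij}$, with $d_{ji}=-d_{ij}$, and reduce $\sum_jd_{ij}$ to a difference $d_i$. Then $\alpha(d_i-b_i)=O(\|b_i\|+k)$ for $0\le i\le k$. Also $\alpha(d_0+\dots+d_k)=O(k^2)$, because the $d_{ij}$ cancel.
\end{proof}

For (a), by Lemma~\ref{reduce}(b) it suffices to show that $N=\alpha_2(d)$ is $O(\log^2n)$ whenever it is finite. Put $\ell=\lceil3\log n\rceil$, and apply Claim~\ref{split} with $k=C\ell$ for a large constant $C$. Among any $\ell$ of the $d_i$, two subsets have sums that reduce to the same difference. The sum over their symmetric difference has $\alpha_2=O(\ell)$. Discard such subsets until fewer than $\ell$ of the $d_i$ remain. This gives $N\le O(\ell N/k)+O(k^2)$, so $N=O(\ell^2)$.

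For (b), suppose that some difference has finite area $N>L^3$, and take $N$ minimal. Apply Claim~\ref{split} with $k=CL$. Each $d_i$ has area less than $N$, and so at most $L^3$. Reduce the partial sums of the $d_i$ to differences $p_j$, and choose $u$ so that all $\tau_{p_j}u$ are defined. Any two of these vertices differ by a vector of area $O(L^4)$. As $X$ is narrow, two among any $L$ of them coincide. So some nonempty interval of the $d_i$ has a sum of area $O(k)$. Discard it, and repeat until fewer than $L$ of the $d_i$ remain. As before $N=O(L^2)$, a contradiction.

The first part of (c) follows from (b). It gives $|2\Gamma|\ge(1-o(1))n/L$, and hence the second part.
\end{proof}

\section{Hamiltonian cycles in colorings with many colors}

We use the following consequence of a theorem of Montgomery, Pokrovskiy \& Sudakov \cite{mps}.
\begin{theorem}\label{mps}
There is an $a>0$ such that the following holds for $1>\varepsilon\ge n^{-a}/a$. If at most $(1-\varepsilon)n$ colors of $G$ have more than $(1-\varepsilon)n/2$ edges, then $G$ has a rainbow Hamiltonian cycle.
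\end{theorem}

Fix $0<\eta\le1/200$. A color, and each of its edges, is \textit{common} if the color has at least $\eta n$ edges, and \textit{rare} otherwise. Let $q$ be the number of common colors. The next lemma, with $\eta\le\varepsilon/20$, implies Theorem~\ref{many}.

\begin{lemma}\label{structure}
Suppose that $G$ has no rainbow Hamiltonian cycle. Then $G$ has a dense set, and one of the following holds.
\begin{enumerate}[label=(\roman*),noitemsep]
\item $G-x$ is a $1$-factorization for some vertex $x$.
\item There are at most $12\eta n$ rare edges and $n-1\le q\le n+2$. If there is a rare edge, then $q\le n+1$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Theorem~\ref{mps} we can choose $\lceil(1-\delta^2)n\rceil$ colors with more than $(1-\delta^2)n/2$ edges each. There are at most $\delta^2n^2$ other edges. The chosen colors and the vertices on at most $\delta n$ other edges form a dense set $X_0$. Also $q=n+O(\delta n)$.

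Let $I$ be the set of vertices on at least $\eta n$ rare edges. It is disjoint from $X_0$, and so it is small. Let $b$ be the number of rare edges of $G-I$. Each vertex of $G-I$ is on at least $s=n-|I|-1-q$ of them, and each of them intersects at most $3\eta n$ of them. If $b>12\eta n$, then $b/3\eta n\ge\max\{4,16s\}$, so we can greedily choose a matching $M$ of $\max\{s,0\}+4$ such edges. Otherwise $s\le0$, and we let $M$ consist of $\min\{b,1\}$ such edges. Put
\[
\sigma^*=q+|M|+2|I|-n=|M|+|I|-1-s.
\]
We claim that $\sigma^*\le2$, and that $\sigma^*\le0$ if $I\ne\emptyset$. The first bound forces $b\le12\eta n$, and gives (ii) if $I=\emptyset$. If $I\neq\emptyset$, the second forces $|I|=1$ and $s=b=0$, which gives (i).

Suppose that the claim fails. Let $\sigma=3$ if $I=\emptyset$, and $\sigma=1$ otherwise. Delete the vertices of $M$ from $X_0$, and permanently discard $\sigma^*-\sigma$ colors of $X_0$. Pass to a dense robust subset $X$, and take $W$ from Theorem~\ref{complete}. Extend $M$ greedily to a frame $F$ that avoids $W$, as follows. Join each vertex of $I$ to $X$ by two rare edges of new colors. Bring every other vertex outside $X$ up to degree two, and use every common color outside $X$ that was not discarded, by edges whose other two elements are unused elements of $X$. Then $X$ and $F$ have $n+\sigma$ colors between them, so a remainder $z$ of $F$ has weight $-2\sigma$.

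If $\sigma=3$, let $F'=F$, and let $S$ consist of three colors outside $F$ given by Lemma~\ref{reduce}(c). If $\sigma=1$, let $x\in I$ have neighbors $a_0,a_0'$ in $F$, and take a difference $d\approx-z-a_0-a_0'$. Form $F'$ by replacing the two edges at $x$ by rare edges $xa,xa'$ on unused elements, where $a,a'\in X$. There are at least $\eta n$ rare edges at $x$, so we can ensure that $c=\tau_d(a)\circ a'$ is a color of $X$ outside $F$. Put $S=\{c\}$. In both cases $z+D(F')-D(F)\approx S$, and Theorem~\ref{complete} gives a rainbow Hamiltonian cycle. This is a contradiction.
\end{proof}

\section{Long rainbow cycles}

Suppose from now on that $G$ has no rainbow cycle on at least $n-1$ vertices. Apply Lemma~\ref{structure} with $\eta=1/200$. In case (i) the colors at $x$ do not appear in $G-x$, so $x$ closes the path given by Theorem~\ref{bmmp} in $G-x$ into a rainbow cycle on $n-1$ vertices. Hence (ii) holds.

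Fix a dense robust set $X$ and the set $W$ of Theorem~\ref{complete}. The elements of $X$ are \textit{good}. The other vertices and common colors are \textit{bad}, and they form a small set. A \textit{spoke} of a bad element is an edge through it whose other two elements are good. Every bad element has $\Omega(n)$ spokes.

A frame is \textit{full} if it contains all bad elements. If such a frame has $\rho$ rare edges, then its demand has weight $2(n-q-\rho)$. A frame is \textit{standard} if it consists of two spokes of each bad vertex and one spoke of each bad color, with no good element repeated. To \textit{insert} a rainbow path forest $J$ into a standard frame, delete the components that share an element with $J$, add $J$, and add spokes on new good elements until we have a full frame. This changes $O(|J|)$ edges.

Let $F$ be standard. For a good vertex $x$ outside $F$, put $y_x=2x$. For a bad vertex $x$, let $-y_x$ be the sum of the four good elements on its spokes in $F$. We can \textit{omit} $x$ in Theorem~\ref{complete} by putting it into $S$, or by deleting its two spokes, respectively. Either way, $D(F')-\widehat S$ decreases by $y_x$.

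We need two lemmas, which we prove after the theorem.

\begin{lemma}\label{random}
Let $\mathcal U$ be a family of at most $n$ sets of $L$ good vertices, and let $Q\subseteq X$ be small. There is a standard frame avoiding $Q$ such that, for every $U\in\mathcal U$ and every difference $d$, at least $L/20$ vertices $x$ satisfy $y_x\approx2u+2d$ for some $u\in U$.
\end{lemma}

\begin{lemma}\label{parity}
Let $F$ be a standard frame avoiding $W$. Call a frame near if it contains all bad vertices and differs from $F$ in $O(\log^2n)$ edges.
\begin{enumerate}[label=(\alph*)]
\item If $G$ is a $1$-factorization, then some near full frame $F'$ has $\psi(D(F'))=0$. Suppose also that $|\overline\Gamma|\le2L$, and that we are given $L^2$ spokes $e$ of a bad vertex $x_0$, all with the same $\psi(e-x_0)$. Then $F'$ can be chosen to contain two of them.
\item If $q\le n$ and $G$ is not a $1$-factorization, then there are a near frame $F'$ and a set $S$ of at most one good color outside $F'$ with $\omega(D(F')-S)=2$ and $\psi(D(F')-S)=0$.
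\item Suppose that there are no rare edges, and that $\psi(D(F'))$ is the same for all full frames $F'$ with $|F\triangle F'|\le200$. Then $\psi$ extends to all elements so that it sums to zero on every edge.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{main}]
We must show that $G$ is the exceptional coloring.

\begin{claim}
$X$ is wide.
\end{claim}
\begin{proof}
Suppose that $X$ is narrow, and first that $G$ is not a $1$-factorization. Take a standard frame avoiding $W$, and insert a rare edge if $q=n-1$. Let $z$ be a remainder of this frame, and choose a set $S_0$ of at most two unused good colors with $\omega(z-S_0)=0$. By Lemma~\ref{area}(c), $\phi(z-S_0-2u)$ takes at least $n/2L$ values as $u$ runs over the unused good vertices. By \eqref{equi}, one of them is $\phi(c)$ for an unused good color $c\notin S_0$. Lemma~\ref{area}(b) and Theorem~\ref{complete}, with $S=S_0\cup\{u,c\}$, give a rainbow cycle on $n-1$ vertices.

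So $G$ is a $1$-factorization. Let $m$ be as in \eqref{equi}. For all but $O(L\delta n)$ good vertices $v$, exactly $m$ good vertices have $\phi$-value $\phi(v)$, and exactly $m$ good colors have $\phi$-value $-2\phi(v)$. These colors lead from $v$ to $m$ other vertices. The good ones among these have $\phi$-value $\phi(v)$, so one of them is bad. For a spoke $e$ of a bad vertex $x$, put $s(e)=-\phi(e-x)$. We have just found a spoke with $s(e)=\phi(v)$. So $s$ takes at least $n/2L$ values, and it takes $\Omega(K/L)$ values at some single bad vertex $x_0$.

Since $|\overline\Gamma|\le2L$, there are spokes $e_1,\dots,e_{L^2}$ of $x_0$ whose values are distinct and congruent modulo $2\Gamma$. Write $s(e_i)=s(e_1)+2\phi(d_i)$ with differences $d_i$, and choose $u$ so that all $u_i=\tau_{d_i}u$ are defined. The $u_i$ are distinct; split them into $L$ sets of size $L$. Apply Lemma~\ref{random} to these sets, avoiding $W$ and the good elements of the $e_i$, to get a frame $F$. Let $F'$ be given by Lemma~\ref{parity}(a), containing two of the $e_i$, and let $z$ be a remainder of $F'$.

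Call $i$ free if $e_i$ meets $F'$ only in $x_0$. All but $O(\log^2n)$ indices are free, so one of our sets $U$ has only free indices. For distinct free $i,j$, let $F_{ij}$ arise from $F'$ by replacing the edges at $x_0$ by $e_i,e_j$, and put $z_{ij}=z+D(F_{ij})-D(F')$. Then
\[
\phi(z_{ij})=\zeta+2\phi(u_i)+2\phi(u_j)
\]
for a fixed $\zeta\in2\Gamma$. Take $L+1$ free indices $j$ with $u_j\notin U$. For each of them, use Lemma~\ref{random} with $2\phi(d)=\zeta+2\phi(u_j)$. It gives a vertex $x$ and some $u_i\in U$ with $\phi(y_x)=\phi(z_{ij})$. As there are $L/20$ choices for $x$, we may assume that $x\notin e_j$ and that $x$ has the same edges in $F$ and $F'$.

Suppose that $x\in e_i$ for every $j$. Then two indices $j$ have the same $i$, hence the same $x$, and hence the same $2\phi(u_j)$, which is impossible. So for some $j$ we can omit $x$ from $F_{ij}$. Lemma~\ref{area}(b) and Theorem~\ref{complete} again give a rainbow cycle on $n-1$ vertices.
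\end{proof}

Let $U$ witness that $X$ is wide. Take $F$ from Lemma~\ref{random} with $\mathcal U=\{U\}$ and $Q=W$.

\begin{claim}\label{enough}
There is no near frame $F'$ with a set $S$ of at most three good colors outside $F'$ such that $\omega(D(F')-S)=2$ and $\psi(D(F')-S)=0$.
\end{claim}
\begin{proof}
Otherwise let $z$ be a remainder of $F'$, and fix $u_0\in U$. Lemma~\ref{area}(a) gives a difference $d$ with $\alpha(z-S-2u_0-2d)=O(\log^2n)$. So $\alpha(z-S-y_x)=O(L^5)$ for at least $L/20$ vertices $x$. One of them has the same edges in $F$ and $F'$. Omitting it gives a rainbow cycle on $n-1$ vertices.
\end{proof}

Claim~\ref{enough} and Lemma~\ref{parity}(a),(b) show that $q\ge n+1$. By Lemma~\ref{reduce}(c), applied to the vectors $d-6o$, every member of $\overline\Gamma$ is $\psi(S)$ for a set $S$ of three good colors outside any given frame. So no near frame has demand of weight $-4$. Hence $q=n+1$, and there is no rare edge, since we could insert it.

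If $x\ne y$ are good vertices, then for most $r$ the colors $x\circ r$ and $y\circ r$ are good, distinct and outside a given frame, and their $\psi$-sum is $\psi(x-y)$. Every member of $\overline\Gamma$ is the $\psi$-value of a difference. So Claim~\ref{enough} shows that $\psi(D(F'))=0$ for every near full frame $F'$, and then that $\psi$ is injective on the good vertices.

By Lemma~\ref{parity}(c) we may extend $\psi$ so that the color of each edge $xy$ has value $\psi(x)+\psi(y)$. The extension is injective on $V$. Indeed, if $x\ne x'$ had the same value, then a suitable color would lead from them to two good vertices with the same value. Put $N=|\overline\Gamma|$. Since $N<2n$, every nonzero member of $\overline\Gamma$ is the sum of two vertex values, and so is the value of a color. Thus $n\le N\le n+2$.

If $N\le n+1$, identify $\overline\Gamma$ with the field of order $N$, and translate so that all nonzero members are vertices. For a primitive element $g$, the cycle $1,g,\dots,g^{N-2}$ has the distinct sums $g^i(1+g)$. So it is rainbow, and it has at least $n-1$ vertices. Therefore $N=n+2$. The $n+1$ colors then correspond bijectively to the nonzero members of $\overline\Gamma$, and $G$ is the exceptional coloring.
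\end{proof}

\begin{proof}[Proof of Lemma~\ref{random}]
Consider a pair $(U,d)$. For $u\in U$ and a good vertex $a$, evaluate $c=u\circ\tau_da$ in $G[X]$, and let $e(u,a)$ be the edge of $G$ that contains $a$ and $c$. Then $\alpha(u+d+a+c)\le5$, and $c$ is injective in each of $u$ and $a$. By (ii), at most $4n$ pairs of a vertex and a common color lie in no edge. So $e(u,a)$ exists for all but $o(Ln)$ choices of $u,a$. If its other end $x$ is good, then $2x\approx2u+2d$. Call $(U,d)$ easy if at least $L/4$ good vertices occur in this way.

Let $V_1$ contain each good vertex independently with probability $1/2$. By the Chernoff bound we may assume the following: $|V_1|\ge0.49n$; every easy pair has at least $L/20$ of its vertices $x$ outside $V_1$; and every bad element has $\Omega(n)$ spokes whose good vertices lie in $V_1$. We use only such spokes, and this deals with the easy pairs. For any other pair, each $a$ has fewer than $L/4$ edges $e(u,a)$ with a good other end. So the set $E$ of edges $e(u,a)$ with $a\in V_1$ and a bad other end has size at least $Ln/3$.

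Treat the bad vertices $x$ in turn. A spoke is available if its good elements avoid $Q$ and all earlier choices. Choose the first spoke $\{x,a,c\}$ uniformly among the available ones. Choose the second available spoke $\{x,a',c'\}$ with $\alpha(a+c-a'-c')\le10$ if possible, and arbitrarily otherwise. Say that $x$ succeeds if its first spoke is some $e(u,a)\in E$ and another available spoke of $x$ has the form $e(u,a')$. In that case $\alpha(y_x-2u-2d)\le20$.

Each good element lies in at most $L$ edges of $E$, so only $O(\delta Ln)$ of them ever become unavailable. At each bad vertex, at most $L$ available edges of $E$ have no such partner. So the conditional probabilities $p_x$ of success always sum to at least $L/4$. If $I_x$ indicates success, then $\prod_x\exp(p_x/2-I_x)$ has expectation at most $1$. Hence the probability of fewer than $L/20$ successes is at most $e^{L/20-L/8}$, and a union bound covers the $O(n^3)$ pairs. Finally, choose the spokes of the bad colors greedily.
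\end{proof}

\begin{proof}[Proof of Lemma~\ref{parity}]
We first confine the problem to a few elements. A \textit{block} is the set of elements of a component of $F$, or a single good element outside $F$. An \textit{option} on a union of at most $20$ blocks replaces the edges of $F$ in this union by other edges contained in it, so that the result is a full frame. Its \textit{shift} is the change in $\psi(D(F))$. Options on disjoint sets can be applied together.

Let $B_1$ be a union of at most two blocks, specified later. Given $B_i$, take a maximal family of options on disjoint sets outside $B_i$ whose shifts are linearly independent over $\F_2$. Let $H_i$ be the span of their shifts, and add their sets to $B_i$ to form $B_{i+1}$. Every option outside $B_{i+1}$ has its shift in $H_i$, so $H_{i+1}\subseteq H_i$. Hence $H_i=H_{i+1}=H_{i+2}$ for some $i=O(\log n)$. Put
\[
H=H_i,\qquad B=B_{i+1},\qquad B'=B_{i+3}\setminus B,\qquad \Gamma'=\overline\Gamma/H,\qquad N=|\Gamma'|.
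\]
Then $h=|B\cup B'|+1=O(\log^2n)$. Every option outside $B$ has its shift in $H$, and $B'$ carries two disjoint families of options that each span $H$.

Let $C$ be the set of common colors, and call the elements of $(V\cup C)\setminus B$ \textit{regular}. We give each element a \textit{label} $\chi$ in $\Gamma'$, and extend $\chi$ additively to sets of elements and to families of edges. Rare colors and elements of $B$ get the label $0$. On regular good elements, $\chi$ is $\psi$ modulo $H$. Now let $x$ be regular and bad, and call a spoke \textit{fresh} if its good elements avoid $F$ and $B$. Replacing a spoke of $x$ in $F$ by a fresh one is an option outside $B$. So we can define $\chi(x)$ in such a way that $\chi$ vanishes on the spokes of $x$ in $F$ and on all its fresh spokes.

Inserting a common edge $e$ disjoint from $B$, using fresh spokes, is an option outside $B$ whose shift is $\chi(e)$ modulo $H$. Therefore
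\begin{equation}\label{zero}
\chi(e)=0\quad\text{for every common edge $e$ disjoint from $B$.}
\end{equation}
In (c), take $B_1=\emptyset$. All shifts are zero, so $B=\emptyset$ and $H=0$, and \eqref{zero} proves (c).

\begin{claim}\label{lift}
Let $S\subseteq C$ with $|S|\le1$. Let $J$ be a rainbow path forest with $O(h)$ edges that avoids $B'\cup S$, has degree two at every vertex of $B$, and uses every color of $B\setminus S$. If $\chi(J)=\chi(C\setminus S)$, then there is a near frame $F'\supseteq J$ with $\psi(D(F')-(S\cap X))=0$. It avoids $S$, contains all other bad elements, and has no rare edge outside $J$.
\end{claim}
\begin{proof}
Insert $J$ using fresh spokes that avoid $B'\cup S$. In doing so, also delete any component that meets $S$, and give no spoke to a color of $S$. All edges outside $J$ then have $\chi=0$. The vector $2V+(C\setminus S)$ minus the sum of all the edges vanishes on $B$ and on the bad elements. So the $\psi$-value in question is $\chi(C\setminus S)+\chi(J)=0$ modulo $H$. One of the two families of options in $B'$ is untouched, and we use it to make the value zero.
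\end{proof}

Let $f(a)$ and $g(a)$ count the regular vertices and the regular colors with label $a$. If a regular vertex $v$ is on no rare edge, then its edges and \eqref{zero} show that $\sum_a|f(a+\chi(v))-g(a)|=O(h)$. At least $0.8n$ vertices are of this kind. Using the maps $\tau_d$, we see that every member of $\Gamma'$ is the sum of the labels of two of them. So \eqref{avg} gives an integer $m$ with
\[
\sum_{a\in\Gamma'}\bigl(|f(a)-m|+|g(a)-m|\bigr)=O(h).
\]
In particular $mN=n+O(h)$ and $m\ge1$. Let $P$ consist of $0$ and of all $a$ with $f(a)\ne m$ or $g(a)\ne m$. Then $|P|=O(h)$.

For $x\in B$, let $E_x$ be the set of edges through $x$ whose other two elements are regular; it has size $\Omega(n)$. The \textit{value} of $e\in E_x$ is $\chi(e)$. Give two \textit{slots} to each vertex of $B$ and one to each color of $B$. A \textit{filling} of a set of slots assigns to each slot at $x$ an edge of $E_x$, with no regular element repeated. Put $T=\lceil\log^3n\rceil$, and call a value \textit{popular} at $x$ if at least $T$ edges of $E_x$ have it. Any assignment of popular values to slots can be realized greedily by a filling that avoids $O(h)$ given regular elements.

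\medskip\noindent\textit{Proof of (b).}
If $q=n$, take $B_1=\emptyset$. Otherwise fix a rare edge, let $B_1$ consist of the blocks of its ends, and let this edge occupy one slot at each end. For a filling $J$ of all slots that avoids $B'$, put $\zeta=\chi(C)+\chi(J)$. Claim~\ref{lift} proves (b) if some regular color outside $J$ has label $\zeta$. It also proves (b) if the edge in some color slot has value $\zeta$, since we may then delete that edge and put its color into $S$.

If $m\ge T$, the first situation always occurs. So assume that $m<T$. Then each label is carried by $O(T)$ elements. Suppose that some $E_x$ has at least $T^2$ values, and fill a slot at $x$ last. Only $O(T)$ values are excluded if we ask that $\zeta\notin P$, that $\zeta$ is not the label of an earlier color of $J$, and that $\zeta$ is not the label of the color of the last edge. (When $x$ is a vertex, the last condition forbids one label for its neighbor.) So again we are in the first situation.

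Hence at most $hT^3$ edges have unpopular values. Choose a regular vertex $v$ with $\chi(v)\notin P+P$ that is on no such edge, on no rare edge, and on no edge with two elements of $B$. Give each color of $B$ that appears at $v$ the value of its edge at $v$, and give the other open slots any popular values. This determines $\zeta$. If some regular color has label $\zeta$, realize the values while avoiding it. Otherwise $\zeta\in P$, so exactly $m$ regular vertices have label $\zeta+\chi(v)$. If one of them is some $u\ne v$, then by \eqref{zero} the color of $uv$ lies in $B$. Its slot has value $\zeta$, and we are in the second situation.

The remaining case is $m=1$ and $\zeta=0$. Claim~\ref{lift} with $S=\emptyset$ then gives a full frame whose remainder $z$ has $\omega(z)=0$ and $\psi(z)=0$. Take a difference $d\approx z$. For most $u$, the vertices $u$ and $\tau_du$ are regular and have the same label, which is outside $P$. So they are equal, and $z\approx0$. Theorem~\ref{complete} now gives a rainbow Hamiltonian cycle, contrary to our assumption.

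\medskip\noindent\textit{Proof of (a).}
Let $B_1$ be the block of $x_0$ if $x_0$ is given, and empty otherwise. By Claim~\ref{lift} we need a filling of all slots that avoids $B'$ and has total value $\chi(C)$.

We ignore the $O(h^2)$ regular elements that lie on an edge with two elements of $B$. For any other regular element $y$, let $J_y$ be the set of edges through $y$ that meet $B$. For a vertex $v$, the set $J_v$ has one edge of $E_x$ for each $x\in B$. For a color $c$, the set $J_c$ has one for each vertex $x\in B$. Sum $\chi$ over all edges through $v$, or through $c$. Since $n$ is even, \eqref{zero} gives
\begin{equation}\label{sums}
\chi(J_v)=\chi(V)+\chi(C),\qquad \chi(J_c)=\chi(V)+\tfrac n2\chi(c).
\end{equation}
So $J_v$ and $J_c$ together supply one edge for each slot, with total $\chi(C)+\frac n2\chi(c)$. They repeat $v$ and $c$, and we have to remove these repetitions. Note also that every member of $\Gamma'$ equals $\chi(c)+\chi(c')$ for the pairs $c=u\circ o$, $c'=\tau_d(u)\circ o$, with a suitable $d$ and all but $o(n)$ vertices $u$.

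Suppose first that all values in $J_y$ are popular for all but $o(n)$ elements $y$. If $4\mid n$, use the values of suitable $J_v$ and $J_c$. Otherwise give the color slots any popular values, and give the vertex slots the values of $J_c$ and $J_{c'}$. By \eqref{sums} these contribute $\chi(c)+\chi(c')$, which we may prescribe.

This case occurs if $m>n^{0.1}$, because at most $hTN$ edges have unpopular values. If $|\overline\Gamma|\le2L$, then $g(0)\ge n/3L$. So we can choose $c$ with $\chi(c)=0$ such that $J_c$ has only popular values, and such that its value at $x_0$ is shared by at least $\sqrt n$ edges of $E_{x_0}$. Then choose $v$ such that $J_v$ has only popular values and has this same value at $x_0$. The total is $\chi(C)$, and the two slots of $x_0$ cancel. We may therefore fill these two slots with any two of the given spokes whose good elements avoid $B\cup B'$. This proves the second assertion of (a).

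Now let $m\le n^{0.1}$. Call $y$ \textit{typical} if $\chi(y)\notin P+P$ and no edge of $J_y$ has a regular element with label in $P$. All but $o(n)$ regular elements are typical. For typical $y$, call an edge of $J_y$ \textit{generic} if its value is outside $P$.

\begin{claim}\label{generic}
If $y$ is typical, then exactly $n-mN$ generic edges of $J_y$ contain a vertex of $B$. If $y$ is also a vertex, then exactly $n-mN$ contain a color of $B$. Each $a\notin P$ is a value in $J_y$ for at most $2mh$ typical elements $y$.
\end{claim}
\begin{proof}
Let $a\in P$. By \eqref{zero} and typicality, the map $w\mapsto w\circ y$ sends the $f(a)$ regular vertices with label $a$ to regular elements with label $a+\chi(y)$. There are $m$ such elements of the relevant type (vertex or color), and the other $m-f(a)$ are sent to vertices of $B$. These give exactly the edges of $J_y$ that have value $a$ and contain a vertex of $B$. So the number of generic ones is $|B\cap V|-\sum_a(m-f(a))=n-mN$.

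If $y$ is a vertex, the same argument shows that $m-g(a)$ edges of $J_y$ have value $a$ and a color in $B$. For $a=0$ there is one fewer, because $y$ is not its own neighbor. As $|C|=n-1$, again $n-mN$ edges are generic.

Finally, let $\{x,y,w\}\in J_y$ have value $a\notin P$, where $x\in B$. Then $\chi(w)=a+\chi(y)\notin P$. There are $m$ regular elements with the type and label of $w$, and $m$ with the type of $x$ and label $a$, and $y$ is in neither class. The edges through $y$ match these two classes, except where they meet $B$. Since $w$ is matched to $B$, so is some $w'$ with label $a$. Thus $y=w'\circ x'$ for some $x'\in B$, and there are at most $2mh$ such choices.
\end{proof}

If $n=mN$, then for typical $y$ all values of $J_y$ lie in $P$. At most $hT|P|$ edges have an unpopular value in $P$, so we are in the case already treated. Otherwise $n-mN\ge2$, because $n$ and $N$ are even.

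Call $\zeta\in\Gamma'$ \textit{flexible} for a set of $k$ slots if these slots have a filling with total $\zeta$ that avoids any given set of at most $T-2k$ regular elements. Let $y$ be a typical element and $c$ a typical color. Place $J_y$ in the first slots of the vertices of $B$, and in the color slots if $y$ is a vertex. Place $J_c$ in the second slots.

\begin{claim}\label{flexible}
For all but $n^{1+o(1)}$ pairs $(y,c)$, the occupied slots can be split into two sets such that, on each set, the total value of the edges placed there is flexible.
\end{claim}
\begin{proof}
Fix slots $i_1,i_2$ in which $J_y$ is generic, and slots $j_1,j_2$ in which $J_c$ is generic. There are $O(h^4)$ choices. The first set is listed as $j_1,i_1$, followed by the other slots of $J_y$ except $i_2$. The second is listed as $i_2,j_2$, followed by the other slots of $J_c$ except $j_1$. We treat the first list; the second is symmetric.

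Count the pairs for which the shortest initial segment that has length at least two and a non-flexible total has a given length $k$ and total $\zeta$. Fix a set $Q$ witnessing that $\zeta$ is not flexible for this segment. If $k\ge3$, then the $k$th edge meets $Q$, since otherwise we could fill the first $k-1$ slots while avoiding $Q$ and the regular elements of this edge. That leaves $O(T)$ choices for $y$. Then $\zeta$ determines the value in slot $j_1$, so Claim~\ref{generic} leaves $2mh$ choices for $c$.

If $k=2$, then either one of the two edges meets $Q$, which again leaves $O(Tmh)$ pairs, or the two edges share a regular element. The latter happens for $O(n)$ pairs over all $\zeta$. Summing over the slots, $k$ and $\zeta$ gives $O(h^6TmN)=n^{1+o(1)}$ pairs.
\end{proof}

For a pair as in Claim~\ref{flexible}, we can fill the two sets one after the other. This gives a filling with total $\chi(J_y)+\chi(J_c)$ that avoids any $O(h)$ given regular elements. If $4\mid n$, take $y$ to be a vertex, and we are done by \eqref{sums}.

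Otherwise take $y$ to be a color. Every member of $\Gamma'$ is $\chi(y)+\chi(c)$ for at least $n/2$ typical pairs. So all but $n^{o(1)}$ members of $\Gamma'$ can be obtained in this way as the total on the vertex slots. By Claim~\ref{generic}, some color $x\in B$ has at least $n/4mh^2\ge n^{0.8}$ values on $E_x$. Fill the color slots while avoiding $B'$, treating $x$ last, so that the total still required is one that can be obtained. Then fill the vertex slots.
\end{proof}

\end{document}
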